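\documentclass[a4paper,11pt,leqno]{amsart}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumerate}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bB}{\mathbb{B}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\Bbar}{\overline{\bB}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\hess}{Hess}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\ric}{Ric}
\DeclareMathOperator{\Ad}{Ad}
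\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Curvature decay and the unit ball]{Curvature decay and the unit ball: compactification of asymptotically locally complex hyperbolic K\"ahler metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the counterpart for the unit ball of the theorem of Siu and Yau on $\bC^n$. A complete simply connected K\"ahler manifold of nonpositive curvature is biholomorphic to the ball if its holomorphic sectional curvature is $-4+O(e^{-as})$, where $s$ is the distance to a point and $a>2$ ($a>4$ in complex dimension two). Both exponents are optimal, and nothing is assumed about derivatives of the curvature. More generally, the same decay outside a convex core produces a real-analytic spherical boundary at infinity. The proof combines an integration argument for the Bianchi identity with harmonic coordinates prescribed at infinity.
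\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{secIntro}

A complete simply connected K\"ahler manifold of constant nonpositive holomorphic sectional curvature is either $\bC^n$ or the unit ball $\bB\subset\bC^n$. A basic question in the function theory of nonpositively curved manifolds is whether the complex structure is still determined when the curvature is only asymptotically constant. For $\bC^n$ the answer is the theorem of Siu and Yau \cite{SY}, see also \cite{GW}: a complete simply connected K\"ahler manifold with $-C(1+s)^{-2-\epsilon}\le\sec\le0$, where $s$ is the distance to a point, is biholomorphic to $\bC^n$. Here we answer the question for the ball.

We give $\bB$ the metric $g_{\bB}$ of holomorphic sectional curvature $-4$. A complete noncompact K\"ahler manifold $(M,g,J)$ is \emph{asymptotically locally complex hyperbolic} (ALCH) of order $a>0$ if its holomorphic sectional curvature satisfies
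\[\hol_g=-4+O(e^{-as}).\]
Some condition on $a$ is needed to single out the ball, because every smoothly bounded strictly pseudoconvex domain in $\bC^n$ carries an ALCH metric of order $2$ \cite{Kl,CY}. If the sectional curvature is merely negatively pinched, a simply connected $M$ need not even be a bounded domain \cite{OA}. The closest earlier results known to us are the following, with orders converted to our normalization.

\begin{enumerate}
\item Seshadri and Verma \cite{SV} showed that a complete simply connected K\"ahler manifold of nonpositive curvature is the ball when $\hol_g$ is \emph{exactly} $-4$ outside a compact set.
\item Bland \cite{Bl1,Bl2} obtained bounded holomorphic functions and a CR boundary under asymptotic conditions on the curvature that are formulated in particular coordinates.
\item Pinoy \cite{Pi1,Pi2} gave intrinsic conditions. If $M$ has a convex core, called an essential subset, if the order is $a>2$, and if in addition $|\nabla R|=O(e^{-as})$, then $M$ has a strictly pseudoconvex CR boundary of class $C^1$. The paper \cite{Pi2} also treats almost Hermitian manifolds.
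\end{enumerate}

The real hyperbolic analogue is better understood. After work of Hu, Qing and Shi \cite{HQS}, Gicquaud \cite{Gi} obtained essentially optimal H\"older compactifications with no assumption on $\nabla R$. His idea is to apply elliptic theory to the complete metric $g$, in weighted local Sobolev spaces, rather than to a compactified metric. Coordinates at infinity are extended to $g$-harmonic functions. The error tensors solve first order elliptic systems of Codazzi type in which the curvature is not differentiated. Their decay comes from integration over windows that move radially, and it is converted into H\"older regularity at the end. We bring this method to bear on the complex structure. Set
\[a_n=2\quad\text{if }n\ge3,\qquad a_2=4.\]

\begin{theorem}\label{thmBall}
Let $M$ be a complete simply connected K\"ahler manifold of complex dimension $n\ge2$ and nonpositive sectional curvature. If $M$ is ALCH of order $a>a_n$, then $M$ is biholomorphic to $\bB$. For every $n\ge 2$ this is false for $a=a_n$.
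\end{theorem}

This follows from a compactification theorem in which the topology is arbitrary. A real hypersurface is called \emph{spherical} if it is locally biholomorphic to $\partial\bB$.

\begin{theorem}\label{thmMain}
Let $M$ be a complete K\"ahler manifold of complex dimension $n\ge2$ which has an essential subset and is ALCH of order $a>a_n$. Then $M$ is biholomorphic to a relatively compact strictly pseudoconvex domain with real-analytic spherical boundary in a complex manifold. If $M$ is Stein, its universal cover is biholomorphic to $\bB$.
\end{theorem}

For K\"ahler manifolds of dimension $n\ge3$ this covers the whole range of Pinoy's theorem, removes its hypothesis on $\nabla R$, and identifies the boundary. We also obtain a complex version of the rigidity theorem of Shi and Tian \cite{ST}.

\begin{cor}\label{corRigidity}
Let $M$ be as in Theorem \ref{thmMain} and Stein. If $\ric\ge-2(n+1)g$ everywhere, or if $\ric\le-2(n+1)g$ everywhere, then $\hol_g\equiv-4$.
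\end{cor}

The number $a_n$ is the weight of the Chern--Moser tensor of the boundary when $n\ge3$, and of its Cartan tensor when $n=2$. For Einstein metrics with $n=2$, the appearance of the Cartan tensor at this order is due to Biquard and Herzlich \cite{BH}. We do not treat the borderline condition $o(e^{-a_ns})$.

The difficulty is that the hypothesis gives no boundary regular enough for these tensors to be defined classically. We therefore stay in the interior. The deviation of $R$ from the model is the curvature of a $PU(n,1)$-connection, which we correct to a flat one by an iteration of the type used by Min-Oo and Ruh \cite{MR}. The linear step is an integration lemma for the Bianchi identity. Components of weight at most $a_n$ are contracted by the radial flow, as in Pansu's work on $L^p$-cohomology \cite{Pa}. The other components are eliminated using Kostant's theorem, as in the constructions of Rumin \cite{Ru} and Calderbank--Diemer \cite{CD}, and an average over a window absorbs the derivatives that this costs. The flat connection gives almost holomorphic charts at infinity of class $C^1$. After replacing them by harmonic charts, we find that $J$ is H\"older continuous up to the boundary with exponent greater than $\frac12$. This is the regularity required by the Newlander--Nirenberg theorem of Hill and Taylor \cite{HT}.

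Section \ref{secPrelim} collects definitions and elementary estimates. The integration lemma is proved in Section \ref{secWindow} and applied in Section \ref{secFlat}. Harmonic charts are the subject of Section \ref{secHarm}. The positive results are completed in Section \ref{secBoundary}, and the examples of order $a_n$ are given in Section \ref{secSharp}.

\section{Preliminaries}\label{secPrelim}

\subsection{Notation}
Throughout, $(M,g,J)$ is a connected complete K\"ahler manifold of complex dimension $n\ge2$. For a tensor $T$, writing $T=O(\phi)$ means $|T|_g\le C\phi$. Let $R^0$ be the curvature tensor of constant holomorphic sectional curvature $-4$ built from $g$ and $J$, and put $\cE=R-R^0$. By polarization, $M$ is ALCH of order $a$ if and only if $\cE=O(e^{-as})$.

On the ball, with $\vartheta=(1-|z|^2)^{-1}\sum\bar z^kdz^k$, we have
\[g_{\bB}=\frac{|dz|^2}{1-|z|^2}+|\vartheta|^2,\qquad \nabla dz^j=-dz^j\otimes\vartheta-\vartheta\otimes dz^j.\]
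As $\vartheta$ is bounded, it follows that
\begin{equation}\label{eqBall}
|dz^j|+|\nabla dz^j|\le C(1-|z|^2)^{1/2},\qquad|\partial_{z^j}|+|\nabla\partial_{z^j}|\le C(1-|z|^2)^{-1}.
\end{equation}
We write $G=PU(n,1)$ for the automorphism group of $\bB$. Its Lie algebra is $\fg=\fu(n)\oplus\fp$, where $\fp=T_0\bB=\bC^n$, and we give it a $U(n)$-invariant Euclidean norm. The first basis vector of $\fp$ is denoted by $H$.

\subsection{Basic definitions}

\begin{definition}[compare \cite{BM,Pi1}]\label{defEssential}
A compact domain $K\subset M$ with smooth boundary $Y$ is \emph{essential} if $Y$ is convex, $\sec_g\le0$ outside $K$, and the outward normal exponential map is a diffeomorphism $[0,\infty)\times Y\to M\setminus\mathring K$.
\end{definition}

Under the assumptions of Theorem \ref{thmBall}, every closed geodesic ball is essential. Until the end of Section \ref{secBoundary} we assume that $M$ is as in Theorem \ref{thmMain}. We take $s=d(K,\cdot)$ and $U_r=\{s>r\}$. We let $\nu=\nabla s$, with flow $\Phi_t$, and we let $S$ be the shape operator of the level sets of $s$. Using $\rho=e^{-2s}$ as a collar coordinate, we attach a copy $M(\infty)=\{\rho=0\}$ of $Y$ to $M$. The result is a compact manifold with boundary $\Mbar$.

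\begin{definition}[\cite{Gi}]
The space $X^{k,p}_\delta$ consists of the tensors $u$ for which $\sup_xe^{\delta s(x)}\|u\|_{W^{k,p}(B(x,1))}$ is finite.
\end{definition}

\subsection{The geometry near infinity}

\begin{lemma}\label{lmGeometry}
We have $S\ge0$. Uniformly as $s\to\infty$, the injectivity radius tends to infinity and
\begin{equation}\label{eqHess}
\hess s=g-ds^2+(ds\circ J)^2+o(1).
\end{equation}
\end{lemma}

\begin{proof}
Let $S_0$ be the endomorphism of $\nu^\perp$ equal to $2$ on $J\nu$ and to $1$ on the orthogonal complement of $J\nu$. It is parallel along normal geodesics, and
\[S'+S^2=-R(\cdot,\nu)\nu=S_0^2+O(e^{-as}).\]
We use the comparison theorem for matrix Riccati equations \cite{EH}. It gives $S\ge0$. Given $\eta\in(0,1)$, put $S_\pm=(1\pm\eta)S_0$. For $r$ large and $s>r$, it also gives
\[S_-\tanh((s-r)S_-)\le S\le S_+\coth((s-r)S_+).\]
This proves \eqref{eqHess}. Fix $s_1>0$ such that $S\ge\frac12$ for $s\ge s_1$.

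Given $\ell>0$, put $r_1=s_1+3\ell$. Suppose that $c$ is a nonconstant geodesic loop of length at most $\ell$ based at a point $x$ with $s(x)>r_1+\ell$. For $r\ge r_1$, let $c_r$ be its radial retraction into $\{s\le r\}$. This loop has length at most $\ell$, and the curvature is nonpositive within distance $2\ell$ of its base point. Hence it lifts, through the exponential map at that point, to a path starting at $0$. The endpoint of the lift is continuous in $r$, and it is either $0$ or longer than the injectivity radius at the base point. It is nonzero for large $r$, and so also for $r=r_1$. But $c_{r_1}$ lies in the compact set $\{s=r_1\}$ and has length at most $\ell e^{-(s(x)-\ell-r_1)/2}$. This is impossible if $s(x)$ is large. Thus far out there are neither short geodesic loops nor nearby conjugate points.
\end{proof}

In particular the harmonic radius of $M$ is bounded below \cite{HH}. We fix a cover of bounded multiplicity by harmonic coordinate balls $B_i$ of uniform size and of diameter at most $2$, in which $g$ is controlled in $W^{2,p}$ for every $p<\infty$. We also fix a subordinate partition of unity $(\psi_i)$ that is bounded in $C^2$. Local elliptic and Sobolev estimates then hold with uniform constants.

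The next lemma is a form of Yu's property A \cite{Yu}, obtained by the usual averaging along rays.

\begin{lemma}[Slowly varying partitions of unity]\label{lmPartition}
For each $\ell\ge1$ there is a smooth locally finite partition of unity $(\chi_i)$ on $U_{s_1+\ell}$ whose supports have diameter at most $2\ell+2$ and which satisfies $\sum_i|d\chi_i|\le C/\ell$. The constant $C$ does not depend on $\ell$.
\end{lemma}

\begin{proof}
Put $\chi_i=\ell^{-1}\int_0^\ell\psi_i\circ\Phi_{-t}\,dt$. On $\nu^\perp$ we have $|d\Phi_{-t}|\le e^{-t/2}$, which bounds the tangential derivatives. In the normal direction, $d\chi_i(\nu)=\ell^{-1}(\psi_i-\psi_i\circ\Phi_{-\ell})$.
\end{proof}

\subsection{The Poisson equation}

\begin{lemma}\label{lmPoisson}
Let $0<\delta<2n<p<\infty$. Let $v$ be a measurable $1$-form and $w$ a measurable function on $M$, both $O(e^{-\delta s})$. Then $\Delta u=\dv v+w$ has a weak solution $u\in X^{1,p}_\delta$.
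\end{lemma}

\begin{proof}
Given a right hand side $\phi$, solve $\Delta u_i=\phi$ in $B_i$ with zero boundary values. Then
\[\Delta\sum\psi_iu_i-\phi=\sum\big(2\langle d\psi_i,du_i\rangle+u_i\Delta\psi_i\big).\]
For $\phi=\dv v+w$, the local $L^p$ theory puts $\sum\psi_iu_i$ in $X^{1,p}_\delta$ and this error in $X^{0,p}_\delta$. For $\phi\in X^{0,p}_\delta$, it puts them in $X^{2,p}_\delta$ and $X^{1,p}_\delta$, so the error is $O(e^{-\delta s})$. After these two steps we may assume $v=0$.

Now solve $\Delta u_k=w$ on $\{s\le k\}$ with zero boundary values. By \eqref{eqHess},
\[\Delta e^{-\delta s}=(\delta^2-2n\delta+o(1))e^{-\delta s}\le-ce^{-\delta s}\]
on some $U_r$, with $c>0$. The maximum principle gives $|u_k|\le C(1+m_k)e^{-\delta s}$, where $m_k=\max_{s\le r}|u_k|$. If $m_k$ were unbounded, a subsequence of $u_k/m_k$ would converge to a nonzero harmonic function tending to zero at infinity, which is impossible. So a subsequence of $u_k$ converges to a solution $u=O(e^{-\delta s})$. Interior estimates give $u\in X^{2,p}_\delta$.
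\end{proof}

\subsection{The Cartan connection}\label{secCartan}
On the unitary frame bundle of $M$, let $\theta$ be the tautological $\fp$-valued form, and let $A$ be the sum of $\theta$ and the Levi-Civita connection form. We regard $A$ as a connection with group $G$. Its torsion part vanishes and $R^0(v,w)=-[v,w]$ for $v,w\in\fp$, so its curvature is
\[dA+\tfrac12[A\wedge A]=\cE.\]
Let $\fg_M$ be the associated bundle with fibre $\fg$, and $d_A$ the exterior covariant derivative on $\fg_M$-valued forms. On $\bB$ the same objects are written $A_0$ and $d_0$. There $A_0$ is the Maurer--Cartan form of $G$, and $d_0^2=0$.

Let $\fg=\fg_{-2}\oplus\dots\oplus\fg_2$ be the eigenspace decomposition of $\ad H$. Put $\fn=\fg_{-1}\oplus\fg_{-2}$ and $\fl=\bR H\oplus\fn$. The corresponding solvable group $L$ acts simply transitively on $\bB$, and $\exp:\fl\to L$ is a diffeomorphism. We identify $L$ with $\bB$. The homomorphism $\beta:L\to\bR$ with $\beta(\exp tH)=t$ is a Busemann function. Its gradient is the left invariant field $H$, and it satisfies \eqref{eqHess} with no error term.

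\begin{lemma}[Comparison with the ball]\label{lmCharts}
Let $r,\eta>0$. If $s(x)$ is large enough, there is a diffeomorphism from $B_{g_{\bB}}(0,r)$ to $B_g(x,r)$ which preserves the distance to the centre, is covered by an isomorphism of unitary frame bundles, and under which
\[|A-A_0|+|g-g_{\bB}|+|ds-d\beta|+|s-s(x)-\beta|\le\eta.\]
\end{lemma}

\begin{proof}
Choose a unitary frame at $x$ with first vector $\nu$. Identify the two balls by their exponential maps, which is possible by Lemma \ref{lmGeometry}, and identify the frame bundles by radial parallel transport. In the radially parallel frame, the pullback of $A$ by $(t,v)\mapsto\exp_x(tv)$ has the form $v\,dt+\alpha_t$, where
\[\partial_t\alpha_t=dv-[v,\alpha_t]+\cE(v,(\alpha_t)_{\fp}),\qquad\alpha_0=0.\]
On $\bB$ the same linear equation holds with $\cE=0$. Hence $A-A_0\to0$ uniformly as $s(x)\to\infty$. The $\fp$-components of $A$ and $A_0$ are orthonormal coframes, so $g-g_{\bB}\to0$ as well.

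By \eqref{eqHess}, the components of $\nu$ along $\exp_x(tv)$ satisfy
\[\dot\nu=v-\langle v,\nu\rangle\nu+\langle v,J\nu\rangle J\nu+o(1).\]
Those of $\nabla\beta$ satisfy this equation without the error term, with the same initial value. Thus $ds-d\beta\to0$, and the last estimate follows by integration.
\end{proof}

\section{An integration lemma}\label{secWindow}

For a $\fg_M$-valued form $\alpha$ on $U_r$, put $\|\alpha\|=\sup_{U_r}e^{as}|\alpha|$. The aim of this section is the following result. No derivative of $\alpha$ appears on the right of its estimates, and this is why we need no bound on $\nabla R$.

\begin{prop}\label{propHomotopy}
There is a constant $C_0$ with the following property. For every large $r$ there is a linear operator $\cI$ of degree $-1$ on smooth $\fg_M$-valued forms over $U_r$ such that $\|\cI\alpha\|\le C_0\|\alpha\|$ in every degree and, for $2$-forms,
\[\|\alpha-d_A\cI\alpha-\cI d_A\alpha\|\le\tfrac14\|\alpha\|.\]
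\end{prop}

\subsection{Components of high weight}
We begin on the ball. The inclusion $L\subset G$ trivializes its frame bundle. In a left invariant coframe, a $\fg$-valued form becomes a function $L\to V=\Lambda\fl^*\otimes\fg$. We call the eigenvalues of $H$ on $V$ \emph{weights}. Thus $d\beta$ has weight $0$, the space $\fn^*$ has weights $1$ and $2$, and $\fg_j$ has weight $j$. Let $\pi$ be the projection of $V$ onto the sum of the spaces of weight at most $a_n$.

\begin{lemma}\label{lmKostant}
There are left invariant differential operators $Q$ and $\Pi$, of degrees $-1$ and $0$, such that $1-\Pi=d_0Q+Qd_0$, and $\Pi=\Pi\pi$ on $2$-forms.
\end{lemma}

\begin{proof}
Let $\alpha_1,\dots,\alpha_n$ be the simple roots of $\fg_{\bC}=\mathfrak{sl}_{n+1}$, and $\tilde\alpha$ their sum. They can be chosen so that $H$ takes the value $1$ on $\alpha_1,\alpha_n$ and $0$ on the others. Kostant's theorem \cite{Ko} gives the lowest weights of the irreducible $\fg_0$-summands of $H^q(\fn,\fg)\otimes\bC$; see \cite[Section 4.2]{CS} for this case. Up to the symmetry of the Dynkin diagram they are
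\[\begin{array}{ll}
2\alpha_1-\tilde\alpha&\text{for }q=1,\\
3\alpha_1+\alpha_2-\tilde\alpha,\quad 2\alpha_1+2\alpha_n-\tilde\alpha\qquad&\text{for }q=2,\ n\ge3,\\
4\alpha_1+2\alpha_2-\tilde\alpha&\text{for }q=2,\ n=2.
\end{array}\]
The element $H$ is central in $\fg_0$, and it acts on these summands by $0$, by $1$ and $2$, and by $4$ respectively. So $H^1(\fn,\fg)$ and $H^2(\fn,\fg)$ vanish in weights greater than $a_n$.

Grade $V$ by the weight $j$ and by the number $\epsilon\in\{0,1\}$ of factors $d\beta$. Let $\partial_{\fn}$ be the differential of $\Lambda\fn^*\otimes\fg$, extended to $V$ so that it anticommutes with $d\beta\wedge$. Let $(Z_i)$ be a graded basis of $\fn$, with dual basis $(Z^i)$. For a function $\alpha:L\to V$ of weight $j$,
\[d_0\alpha=\partial_{\fn}\alpha+d\beta\wedge(H\alpha+j\alpha)+\sum_iZ^i\wedge Z_i\alpha,\]
where $H$ and $Z_i$ act as left invariant vector fields. The first term preserves $j$ and $\epsilon$. The others do not lower $j$, and they raise $j+\epsilon$.

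Choose an inner product on $V$ for which the bigrading is orthogonal, and let $\kappa$ be the pseudo-inverse of $\partial_{\fn}$. It preserves the bigrading. By the vanishing above, $\partial_{\fn}\kappa+\kappa\partial_{\fn}=1$ on $2$-forms of weight greater than $a_n$. Hence $N=1-d_0\kappa-\kappa d_0$ preserves this class of forms and raises $j+\epsilon$ on it. Some power $\Pi=N^m$ therefore annihilates it. Since $N$ commutes with $d_0$, we may take $Q=\kappa(1+N+\dots+N^{m-1})$.
\end{proof}

\subsection{Moving windows in the ball}
Call a path $c$ in $L$ \emph{outgoing} if $d\beta(\dot c)\ge\frac12|\dot c|$. A \emph{window operator} of size $T$ is an operator
\[(\mathcal A\alpha)(x)=\int_Ldm(h)\,\alpha(xh),\]
where $m$ is a finite $\mathrm{End}(V)$-valued measure, and each point of its support is reached from the identity by an outgoing path of length at most $T$. These operators preserve smoothness. If $[\mathcal A]=\int e^{-a\beta}\,d|m|$, then
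\[e^{a\beta(x)}|\mathcal A\alpha(x)|\le[\mathcal A]\sup_{x\,\mathrm{supp}(m)}e^{a\beta}|\alpha|.\]
Under composition, sizes add and $[\,\cdot\,]$ is submultiplicative.

\begin{lemma}\label{lmWindow}
There are window operators $\cI_0$ and $\cR_0$ with $[\cR_0]\le\frac1{16}$ such that every smooth $2$-form satisfies
\[\alpha=d_0\cI_0\alpha+\cI_0d_0\alpha+\cR_0\alpha.\]
\end{lemma}

\begin{proof}
For $h\in L$ put $(\Theta_h\alpha)(x)=h\cdot\alpha(xh)$, using the natural action of $L$ on $V$. This is the pullback by right translation followed by $\Ad(h)$, and it commutes with $d_0$. For $Z\in\fl$, Cartan's formula reads $d_0\iota_Z+\iota_Zd_0=\mathcal L_Z+\ad Z$. Integrating it gives
\[1-\Theta_{\exp Z}=d_0k_Z+k_Zd_0,\qquad k_Z=-\int_0^1\Theta_{\exp tZ}\,\iota_Z\,dt.\]
Choose $\varphi\in C_c^\infty(\fl)$ of integral $1$, supported in $\{|Z-H|<\frac12\}$, and set
\[\cM=\int\varphi(Z)\Theta_{\exp Z}\,dZ,\qquad k=\int\varphi(Z)k_Z\,dZ.\]
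The paths $t\mapsto\exp tZ$ are outgoing for these $Z$, so $\cM$ and $k$ are window operators. The measure of $\cM$ has a smooth density on $L$. Integration by parts then shows that $\cM Q$ and $\cM\Pi$ are window operators too.

Let $\tau>0$ and $\Theta=\Theta_{\exp\tau H}$. Since
\[1-\cM\Pi\Theta=(1-\cM)+\cM(1-\Theta)+\cM(1-\Pi)\Theta,\]
the required identity holds with
\[\cI_0=k+\cM k_{\tau H}+(\cM Q)\Theta,\qquad\cR_0=(\cM\Pi)(\pi\Theta).\]
The measure of $\pi\Theta$ is a point mass at $\exp\tau H$. It multiplies weight $j$ by $e^{j\tau}$ if $j\le a_n$, and by $0$ otherwise. Therefore $[\cR_0]\le Ce^{(a_n-a)\tau}$ with $C$ independent of $\tau$. As $a>a_n$, it suffices to take $\tau$ large.
\end{proof}

\subsection{Proof of Proposition \ref{propHomotopy}}
Let $T$ bound the sizes of $\cI_0$ and $\cR_0$. We shall choose $\ell$ large, then $\eta$ small, and then $r$ large. Take the partition of unity of Lemma \ref{lmPartition}. For each $i$ such that the support of $\chi_i$ meets $U_r$, apply Lemma \ref{lmCharts} at a point of the intersection, with radius $2\ell+T+3$. Put $e_i=A-A_0$ in this chart, and let $\cI_i,\cR_i$ be the operators corresponding to $\cI_0,\cR_0$.

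If $\eta<\frac12$, then $s$ increases along outgoing paths. So the window of a point of $U_r$ near the support of $\chi_i$ lies in $U_r$, and also in the chart. Thus
\[\cI\alpha=\sum_i\chi_i\,\cI_i\alpha\]
is well defined and smooth for forms $\alpha$ on $U_r$. For small $\eta$, the weighted norms of $M$ and of $\bB$ agree in the chart up to the constant $e^{as}$ evaluated at its centre and a factor close to $1$. On the support of $\chi_i$ we then have
\[e^{as}|\cI_i\alpha|\le2[\cI_0]\,\|\alpha\|,\qquad e^{as}|\cR_i\alpha|\le\tfrac18\|\alpha\|.\]
So we can take $C_0=2[\cI_0]$. For a $2$-form, Lemma \ref{lmWindow} gives
\[\alpha-d_A\cI\alpha-\cI d_A\alpha=\sum_i\chi_i\big(\cR_i\alpha-[e_i\wedge\cI_i\alpha]-\cI_i[e_i\wedge\alpha]\big)-\sum_id\chi_i\wedge\cI_i\alpha.\]
The norm of the right hand side is at most $\big(\frac18+CC_0(\eta+\ell^{-1})\big)\|\alpha\|$, with $C$ independent of $\ell$, $\eta$ and $r$. The proposition follows.\qed

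\section{Construction of charts at infinity}\label{secFlat}

\subsection{A flat connection}

\begin{lemma}\label{lmFlat}
For large $r$ there is a continuous $\fg_M$-valued $1$-form $b=O(e^{-as})$ on $U_r$ with the following property. Let $B$ be a coordinate ball in $Y$, and fix a unitary frame field on $(r,\infty)\times B$. Then there is a $C^1$ map $\Psi:(r,\infty)\times B\to G$ such that
\[\Psi^{-1}d\Psi=A+b.\]
\end{lemma}

\begin{proof}
Put $b_0=0$. Given $b_k$, let $\Omega_k$ be the curvature of $A+b_k$, and set $c_k=\cI\Omega_k$ and $b_{k+1}=b_k-c_k$. The Bianchi identity is $d_A\Omega_k=-[b_k\wedge\Omega_k]$. Hence
\[\Omega_{k+1}=(\Omega_k-d_A\cI\Omega_k-\cI d_A\Omega_k)-\cI[b_k\wedge\Omega_k]-[b_k\wedge c_k]+\tfrac12[c_k\wedge c_k].\]
On $U_r$ we have $\|[\alpha\wedge\alpha']\|\le Ce^{-ar}\|\alpha\|\|\alpha'\|$. Let $m=\sup_Me^{as}|\cE|$, and suppose that $\|\Omega_j\|\le2^{-j}m$ for $j\le k$. Then $\|b_k\|\le2C_0m$, and
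\[\|\Omega_{k+1}\|\le\big(\tfrac14+CC_0^2me^{-ar}\big)\|\Omega_k\|\le\tfrac12\|\Omega_k\|\]
if $r$ is large. By induction, $\|\Omega_k\|\to0$ and $b_k$ converges in norm to a continuous form $b$.

In the given frame, solve $\Psi_k^{-1}d\Psi_k=A+b_k$ along the coordinate segments issuing from a base point, with $\Psi_k=1$ at that point. The smooth maps $\Psi_k$ converge locally uniformly to a map $\Psi$. The gauge transformed connection form $\Ad(\Psi_k)(A+b_k-\Psi_k^{-1}d\Psi_k)$ vanishes along these segments. It is therefore recovered from its curvature $\Ad(\Psi_k)\Omega_k$ by the integral formula of the Poincar\'e lemma, and it tends to zero locally uniformly. So $\Psi_k\to\Psi$ in $C^1_{\rm loc}$, and $\Psi$ solves the equation.
\end{proof}

The map $\Psi$ is unique up to left multiplication by a constant. A change of frame multiplies it on the right by a map into $U(n)$. Thus
\[f=\Psi\cdot0\]
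is a locally defined $C^1$ map into $\bB$, canonical up to composition with an element of $G$. Composing $\theta$ with the differential at $0$ of the automorphism $\Psi(x)$ gives a complex linear isometry $\sigma:T_xM\to T_{f(x)}\bB$ of class $C^1$ in $x$. The $\fp$ and $\fu(n)$ components of the equation for $\Psi$ say that
\begin{equation}\label{eqSigma}
df-\sigma=O(e^{-as}),\qquad\nabla\sigma=O(e^{-as}).
\end{equation}

\subsection{Extension to the boundary}

\begin{prop}\label{propChart}
Near each point of $M(\infty)$, the map $f$ extends to a $C^1$ diffeomorphism from an open subset of $\Mbar$ onto an open subset of $\Bbar$. In particular $1-|f|^2$ is comparable to $\rho=e^{-2s}$ there.
\end{prop}

\begin{proof}
Use a unitary frame that is parallel along normal geodesics and has first vector $\nu$, so that $A(\nu)=H$. All limits below are locally uniform on $B$. The map $\widehat\Psi=\Psi\exp(-sH)$ satisfies
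\[\widehat\Psi^{-1}\partial_s\widehat\Psi=\Ad(\exp sH)\,b(\nu)=O(e^{(2-a)s}).\]
Since $a>2$, it converges in $G$ as $s\to\infty$. Hence $f=\widehat\Psi\cdot(\tanh s,0,\dots,0)$ extends continuously, and it maps $M(\infty)$ into $\partial\bB$.

Let $Z(s):T_xY\to\nu^\perp$ be the differential of the normal flow, written in our frame. Then $Z'=SZ$ and $Z''=(S_0^2+O(e^{-as}))Z$. The matrix
\[Z_1=e^{-sS_0}(Z'+S_0Z)\]
is invertible, and $Z=(S+S_0)^{-1}e^{sS_0}Z_1$, where $|(S+S_0)^{-1}|\le1$. Therefore
\[Z_1'=e^{-sS_0}(Z''-S_0^2Z)=O(e^{(1-a)s})Z_1,\]
and $Z_1$ has an invertible limit. The matrix $Z_2=e^{-sS_0}Z$ satisfies $Z_2'=Z_1-2S_0Z_2$. So it also has an invertible limit, namely $(2S_0)^{-1}\lim Z_1$. In particular, the coordinate vector fields of $\Mbar$ are $O(e^{2s})$.

Now $df=\widehat\Psi_*\circ D_s\circ(\theta+b_{\fp})$. Here $\widehat\Psi_*$ is the differential of the automorphism $\widehat\Psi$ at $(\tanh s,0,\dots,0)$, which has an invertible limit, and
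\[D_s=\mathrm{diag}\big((\cosh s)^{-2},(\cosh s)^{-1},\dots,(\cosh s)^{-1}\big)\]
is the differential of $\exp sH$ at $0$. On the coordinate fields of $\Mbar$, the term $D_sb_{\fp}$ is $O(e^{(1-a)s})$. Next, $D_s\theta(\partial_\rho)\to-2H$. Finally, on $TY$ the map $D_s\theta=D_se^{sS_0}Z_2$ converges to an isomorphism onto the real orthogonal complement of $H$. So $df$ extends continuously to the boundary and is invertible there.
\end{proof}

\section{Harmonic charts}\label{secHarm}

In the chart $f$ the complex structure is only known to be continuous. We now improve the chart. Fix a point $\hat p\in M(\infty)$ and a neighborhood $W$ of it in $\Mbar$ on which Proposition \ref{propChart} holds with uniform constants. As $a>2$, we can choose $\delta$, $\gamma$ and $p$ with
\[3<\delta<\min(4,1+a),\qquad\gamma=\frac{\delta-2}2\in\Big(\frac12,1\Big),\qquad1-\frac{2n}p\ge\gamma.\]

\begin{prop}\label{propHarm}
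There are $g$-harmonic functions $y^1,\dots,y^n$ on $W\cap M$ with the following properties near $\hat p$.
\begin{enumerate}[(i)]
\item The map $y$ extends to a $C^1$ diffeomorphism from an open subset of $\Mbar$ onto an open subset of $\Bbar$, and $y=f$ on $M(\infty)$.
\item The bundle $T^{0,1}M$ is spanned by fields $\partial_{\bar y^k}+\sum_j\mu^j_k\partial_{y^j}$. Extended by zero outside $\bB$, the matrix $\mu$ belongs to $C^{0,\gamma}\cap W^{1,2}$ on a neighborhood of $f(\hat p)$ in $\bC^n$.
\end{enumerate}
\end{prop}

\subsection{Construction of the coordinates}
The forms $\lambda^j=dz^j\circ\sigma$ are of class $C^1$ and of type $(1,0)$. By \eqref{eqBall} and \eqref{eqSigma},
\[df^j-\lambda^j=O(e^{-(1+a)s}),\qquad\nabla\lambda^j=\sigma^*(\nabla dz^j)+O(e^{-(1+a)s}).\]
The tensor $\nabla dz^j$ is symmetric and traceless, and $\sigma$ is an isometry. Hence
\begin{equation}\label{eqLambda}
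d\lambda^j=O(e^{-(1+a)s}),\qquad\dv\lambda^j=O(e^{-(1+a)s}).
\end{equation}
Apply Lemma \ref{lmPoisson} to $v=df^j-\lambda^j$ and $w=\dv\lambda^j$, both extended by zero outside $W$. This is allowed because $\delta<4\le2n$. We obtain $u^j\in X^{1,p}_\delta$ such that
\[y^j=f^j-u^j\]
is weakly harmonic, and so smooth, on $W\cap M$.

\subsection{A Codazzi-type system}
Consider the error
\[E^j=dy^j-\lambda^j=(df^j-\lambda^j)-du^j.\]
It lies in $X^{0,p}_\delta$ on $W$. Because $y^j$ is harmonic, it solves
\[dE^j=-d\lambda^j,\qquad\dv E^j=-\dv\lambda^j.\]
This first order system has injective symbol, and its right hand side is controlled by \eqref{eqLambda}. Unit balls of $g$ shrink to points of $\Mbar$ as $s\to\infty$. So, after shrinking $W$, the interior $L^p$ estimate in harmonic coordinates gives
\begin{equation}\label{eqError}
E^j\in X^{1,p}_\delta\quad\text{on }W.
\end{equation}
By the Sobolev embedding, $E^j$ and $u^j$ are $O(e^{-\delta s})$, and hence so is $du^j$. The coordinate fields of $\Mbar$ are $O(e^{2s})$. Thus $u^j$ extends to a $C^1$ function on $W$ which vanishes on $M(\infty)$ together with its differential. This proves (i).

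\subsection{H\"older regularity of the complex structure}
The frame dual to $(\lambda^k)$ is $\xi_k=\sigma^{-1}\partial_{z^k}$. By \eqref{eqBall} and \eqref{eqSigma}, both $\xi_k$ and $\nabla\xi_k$ are $O(e^{2s})$. By \eqref{eqError}, the functions
\[P^j_k=E^j(\xi_k),\qquad\widetilde P^j_k=E^j(\bar\xi_k)\]
therefore lie in $X^{1,p}_{\delta-2}$. On $T^{0,1}M$ we have $dy=\widetilde P\bar\lambda$ and $d\bar y=(1+\overline P)\bar\lambda$. So, near $\hat p$, this bundle has the form stated in (ii), with
\[\mu=\widetilde P(1+\overline P)^{-1}\in X^{1,p}_{2\gamma}.\]
In particular $|\mu|\le C\rho^\gamma$.

In the chart $y$, the function $\rho$ is comparable to the Euclidean distance to the sphere, and $g\le C\rho^{-2}|dy|^2$. Let $x,x'$ be two points at Euclidean distance $t$, with $x\in\bB$, and fix a small $c>0$. If $t\le c\rho(x)$, then $d_g(x,x')\le Ct/\rho(x)$, and Morrey's inequality gives
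\[|\mu(x)-\mu(x')|\le C\rho(x)^\gamma\,(t/\rho(x))^\gamma=Ct^\gamma.\]
If $t>c\rho(x)$, both points are within $Ct$ of the sphere, and the same bound follows from $|\mu|\le C\rho^\gamma$. Thus $\mu\in C^{0,\gamma}$.

The Euclidean gradient of $\mu$ is at most $C\rho^{-1}|d\mu|_g$. On each ball $B_i$, the function $\rho$ is comparable to a constant, and so is the ratio of Lebesgue measure to Riemannian measure. Summing over these balls, we bound the Euclidean Dirichlet integral of $\mu$ inside $\bB$ by a multiple of the Lebesgue integral of $\rho^{2\gamma-2}$. The latter is finite because $\gamma>\frac12$. Since $\mu$ is continuous and vanishes on the sphere, its extension by zero lies in $W^{1,2}$. This proves Proposition \ref{propHarm}.\qed

\section{Holomorphic charts and uniformization}\label{secBoundary}

We use two known results. The first involves the product of a $C^{0,\gamma}$ function with a derivative of another, which is a well defined distribution when $\gamma>\frac12$.

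\begin{theorem}[Hill--Taylor \cite{HT}]\label{thmHT}
Let $\mu$ be a matrix function of class $C^{0,\gamma}$, $\gamma>\frac12$, near a point $q\in\bC^n$, with $\mu(q)=0$. If the fields $\partial_{\bar y^k}+\sum_j\mu^j_k\partial_{y^j}$ commute in the sense of distributions, then they annihilate a system of $C^1$ complex coordinates near $q$.
\end{theorem}

\begin{theorem}[Nemirovski--Shafikov \cite{NS}]\label{thmNS}
The universal cover of a strictly pseudoconvex Stein domain with real-analytic spherical boundary is biholomorphic to the ball.
\end{theorem}

\subsection{Proof of Theorem \ref{thmMain}}
We continue the complex structure across the boundary, a device used for smooth structures by Hanges and Jacobowitz \cite{HJ}. Let $y$ and $\mu$ be as in Proposition \ref{propHarm}, and put $q=f(\hat p)$. As $\mu\in C^{0,\gamma}\cap W^{1,2}$, the commutators in Theorem \ref{thmHT} are $L^2$ vector fields, given almost everywhere by the classical formula. They vanish in $\bB$ because $J$ is integrable, and outside $\Bbar$ because $\mu=0$. Let $w$ be the coordinates provided by that theorem.

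Outside $\Bbar$, the map $w$ is holomorphic in the usual sense. This is the strictly pseudoconcave side of the sphere, and $n\ge2$. By the Hartogs--Levi extension theorem, the restriction of $w$ to this side extends to a holomorphic map $\tilde w$ near $q$. Its differential at $q$ is that of $w$, so it is invertible. The local $C^1$ diffeomorphism $\tilde w^{-1}\circ w$ is the identity outside $\bB$, and hence preserves both sides of the sphere. Therefore
\[F=\tilde w^{-1}\circ w\circ y\]
is a $C^1$ chart from a neighborhood of $\hat p$ in $\Mbar$ onto an open subset of $\Bbar$. It is holomorphic on $M$, and it equals $f$ on $M(\infty)$.

The transition map between two such charts is holomorphic in the ball and continuous up to the sphere. On the sphere it locally agrees with an element of $G$. By boundary uniqueness it agrees with that element near the sphere. Hence, over a thin collar $[0,\epsilon)\times Y$ of $M(\infty)$, the charts $F$ define a $C^1$ section of a flat $\bC P^n$-bundle with group $G$.

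Extend the bundle and the section to $(-\epsilon,\epsilon)\times Y$. After decreasing $\epsilon$, the section is still a local diffeomorphism in each flat trivialization. Pulling back the complex structure of $\bC P^n$, we obtain a complex manifold $M'\supset\Mbar$ in which $M$ is locally equivalent to $\bB$ near every boundary point. This is the first assertion. If $M$ is Stein, then so is a slightly larger strictly pseudoconvex domain in $M'$, and Theorem \ref{thmNS} gives the second.\qed

\subsection{Proof of Theorem \ref{thmBall} for $a>a_n$}
Here $M$ is Stein \cite{GW} and simply connected, so Theorem \ref{thmMain} applies. One can also conclude directly, in the spirit of \cite{CJ}. The collar is simply connected, so the charts combine into a single holomorphic map $F$ near infinity, with $|F|\to1$. By Hartogs' theorem $F$ extends to $M$, and by the maximum principle it is a proper map into $\bB$. The zero set of its Jacobian is a compact hypersurface in a Stein manifold, and so it is empty. Thus $F$ is a covering of $\bB$, and hence a biholomorphism.\qed

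\subsection{Proof of Corollary \ref{corRigidity}}
Let $\Xi$ be the closed $(1,1)$-form associated with $\ric+2(n+1)g$. It is semidefinite and $O(e^{-as})$. Choose a defining function $\phi$ for $M\subset M'$ that is strictly plurisubharmonic near $\Mbar$, and put $\omega'=i\partial\bar\partial\phi$. Then $\phi=O(e^{-2s})$. By \eqref{eqBall}, \eqref{eqSigma} and Proposition \ref{propChart}, we also have $\omega'=O(e^{-2s})$.

Let $\chi_r=\chi(s-r)$, where $\chi$ decreases from $1$ to $0$ on $[0,1]$. By \eqref{eqHess}, the form $i\partial\bar\partial\chi_r$ is uniformly bounded, and its support has volume $O(e^{(2n+\eta)r})$ for every $\eta>0$. Stokes' theorem gives
\[\int_M\chi_r\,\Xi\wedge(\omega')^{n-1}=\int_M\phi\,i\partial\bar\partial\chi_r\wedge\Xi\wedge(\omega')^{n-2}=O(e^{(2+\eta-a)r}).\]
Taking $\eta<a-2$ and letting $r\to\infty$, we find $\Xi=0$. The lift of $g$ to the universal cover $\bB$ is then a complete K\"ahler--Einstein metric with the same constant as $g_{\bB}$. Such a metric is unique \cite{CY}, so it equals $g_{\bB}$.\qed

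\section{Optimality of the decay rates}\label{secSharp}

For $0<\epsilon<1$, let
\[D_\epsilon=\{\phi_\epsilon>0\},\qquad\phi_\epsilon=1-|z|^2-\epsilon\,\mathrm{Re}\big((z^1)^2\big).\]
By a theorem of Webster \cite{We}, this ellipsoid is not biholomorphic to $\bB$ when $n\ge2$. The next proposition, assembled from classical facts, therefore completes the proof of Theorem \ref{thmBall}.

\begin{prop}
For small $\epsilon$, the domain $D_\epsilon$ carries a complete K\"ahler metric of negative sectional curvature which is ALCH of order $a_n$.
\end{prop}

\begin{proof}
Let $\phi$ be a smooth defining function, positive in $D_\epsilon$, such that $g'_{j\bar k}=-\phi_{j\bar k}$ is positive definite on the closure. The metric $g_{j\bar k}=-(\log\phi)_{j\bar k}$ is complete. Measuring segments normal to the boundary gives $s\le-\frac12\log\phi+C$, that is, $\phi=O(e^{-2s})$. The curvature formula of \cite{Kl} and \cite[Section 1]{CY}, together with $g\ge g'/\phi$, yields
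\[|\cE|_g\le C(n)\,\phi\left(|R'|+\frac{|(\nabla'd\phi)^{2,0}|^2}{\phi+|\partial\phi|^2}\right),\]
where the primes and the norms on the right refer to $g'$. The bracket vanishes for $\phi=\phi_0$, and it is uniformly small if $\phi$ is $C^4$-close to $\phi_0$. In that case $g$ is negatively curved and ALCH of order $2$. For $n\ge3$ we take $\phi=\phi_\epsilon$.

For $n=2$ we take Fefferman's defining function $\phi$, which solves his Monge--Amp\`ere equation up to $O(\phi^3)$ \cite{Fe}. It is obtained from $\phi_\epsilon$ by an explicit differential expression that fixes exact solutions. So it tends smoothly to $\phi_0$ as $\epsilon\to0$, and $g$ is negatively curved for small $\epsilon$. Starting from another defining function changes $\phi$ by a smooth multiple of $\phi^4$. A holomorphic change of coordinates multiplies it by a power of the modulus of the Jacobian, which does not affect $g$.

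By \cite{CM}, each boundary point has holomorphic coordinates $(z,w)$, with uniform bounds, in which the domain is defined by $2\,\mathrm{Re}\,w-|z|^2$ plus terms of weight at least $6$. Here $z$ has weight $1$ and $w$ has weight $2$. Fefferman's construction commutes with the dilations $(z,w)\mapsto(tz,t^2w)$. So in these coordinates
\[t^{-2}\phi(tz,t^2w)=2\,\mathrm{Re}\,w-|z|^2+O(t^4)\quad\text{in }C^\infty_{\rm loc}.\]
Given $x$ near the boundary, use the coordinates at the nearest boundary point and take $t^2=\phi(x)$. The rescaled point stays in a fixed compact subset of $\{2\,\mathrm{Re}\,w>|z|^2\}$. There the rescaled metric differs from the complex hyperbolic one by $O(t^4)$ in $C^2$. Hence $\cE=O(\phi^2)=O(e^{-4s})$.
\end{proof}

\end{document}
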